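\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb,amsthm}
\usepackage[leqno]{amsmath}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bx}{\mathbf x}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\ii}{\mathrm i}
\newcommand{\core}{\operatorname{core}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\noi}{\noindent}
\newcommand{\cqfd}{\hfill$\blacksquare$\medskip}

\title{\textsc{Limits of multiplicative inhomogeneous random formulas: The critical window of random 2-SAT}}
\author{Claude}
\date{Autonomous unpublished manuscript}

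\begin{document}
\maketitle

\begin{abstract}
We determine the scaling limit of random 2-SAT in its critical window. For a uniform formula with $n$ variables and $n+\lambda n^{2/3}$ clauses, the probability of satisfiability converges to an explicit series of Airy-type integrals $f(\lambda)$. This function satisfies $f(0)\approx0.9062$ and $f(\lambda)\sim3^{-1/2}\exp(-4\lambda^3/27)$ as $\lambda\to\infty$. More generally, we treat formulas whose variables carry weights, in all the Aldous--Limic regimes of multiplicative random graphs, including those of power-law weights. We prove that the contradictory part of the formula, seen as a finite graph with edge lengths, converges to a continuum object, and we compute the density of this object. The proof starts from a signed expansion over strong components. We show that, along a contour that moves with the size of the components, the expansion converges absolutely and uniformly in $n$.
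\end{abstract}

\section{Introduction}

\noi\textbf{Motivation and results.}
The scaling limits of critical multiplicative (or rank-one) random graphs were constructed by Broutin, Duquesne and Wang \cite{BDW1,BDW2}. They are indexed by the parameters that Aldous and Limic \cite{AlLi98} found for the multiplicative coalescent, and they include the limit of the Erd\H{o}s--R\'enyi graph \cite{Al97,ABG12}. One classical structure with the same critical exponents has remained outside this theory: the random 2-SAT formula.

Let $F(n,m)$ consist of $m$ distinct clauses, chosen uniformly among the $4\binom n2$ disjunctions of two literals on distinct variables. The formula stops being satisfiable when $m$ is close to $n$ \cite{CR92,Go96}. Bollob\'as, Borgs, Chayes, Kim and Wilson \cite{BBCKW} proved in 2001 that this happens in the window $m=n+\lambda n^{2/3}$. To our knowledge, it has remained open whether the probability of satisfiability has a limit inside the window. Explorations like those of \cite{Al97,BDW1} do not apply directly. When the exploration of a literal meets a contradiction, one has to go back and explore the negations of literals that have already been visited.

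Our first result (Theorem \ref{thm:uniform}) answers this question. For every real $\lambda$,
\begin{equation}\label{eq:f}
\bP\big(F(n,\lfloor n+\lambda n^{2/3}\rfloor)\text{ is satisfiable}\big)\ \longrightarrow\ f(\lambda)=\sum_{r\ge0}\frac{E_r}{\ii\sqrt\pi}\int_{z_0-\ii\infty}^{z_0+\ii\infty}e^{z^3-\lambda z^2}(2z-\lambda)^{\frac12-3r}\,dz ,
\end{equation}
where $z_0>\max(\lambda/2,0)$. The rational numbers $E_r=1,-\frac18,-\frac{33}{128},-\frac{1433}{1024},\dots$ are given by a simple recurrence.

We derive \eqref{eq:f} from a general limit theorem (Theorem \ref{thm:main}). Give each variable a weight, and let a clause appear at a rate proportional to the product of the weights of its variables. The clauses that take part in a contradiction form a subdivision of a small formula, the \emph{kernel}. We prove that the kernel and the rescaled lengths of its edges converge jointly, for all the parameters $(\alpha,\beta,\bc)$ of Aldous and Limic, and we give the density of the limit. The limit depends on the weights only through these parameters. Limit laws follow for the probability of satisfiability, for the time at which a growing formula becomes unsatisfiable, and for the number of clauses that an optimal assignment violates.

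The proof has three steps. First, inclusion--exclusion expresses the law of the contradictions as a signed sum over formulas that are disjoint unions of strong components. Second, the long paths and the cycles of these formulas are summed exactly. Because the rates are multiplicative, the result is an integral, over a complex variable $z$ and a total length $t$, of a product with one factor for each variable. The third step is the main new point. We bound the remaining sum over all kernels by taking absolute values. On the line $\operatorname{Re}z=\sqrt t$, each variable contributes at most $1$ to this bound. Slightly to the left of that line, the product decays in $t$ and in $\operatorname{Im}z$, at a rate governed by the Laplace exponent of the L\'evy process of \cite{BDW1}.

\medskip
\noi\textbf{Background and related work.}

\smallskip
\noi$\bullet$ \textit{The 2-SAT window.} It is shown in \cite{BBCKW} that the probability of satisfiability is $1-\Theta(|\lambda|^{-3})$ on the left of the window and $\exp(-\Theta(\lambda^3))$ on its right. Kim \cite{Kim08} found the constant $1/16$ on the left. Dovgal \cite{Do19} described the contradictory components in that regime, where their kernels are cubic. The order of the optimum of MAX 2-SAT near the threshold was studied in \cite{CGHS}. Thresholds for inhomogeneous formulas were obtained in \cite{CFS07,FR19}.

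\smallskip
\noi$\bullet$ \textit{Exact enumeration.} The closest work is that of Dovgal, de Panafieu and Ravelomanana \cite{DPR}. They found the generating function of satisfiable formulas and used it to predict the limit curve numerically, leaving the asymptotic analysis open. Proposition \ref{prop:identity} is a weighted, probabilistic version of their identity. The underlying inclusion--exclusion goes back to Robinson \cite{Ro73}. Reduction to kernels is the method of Wright \cite{Wr77} and of Janson, Knuth, {\L}uczak and Pittel \cite{JKLP}. Gaussian integrals were used to obtain Airy functions by Flajolet, Salvy and Schaeffer \cite{FSS} for graphs, and by Dovgal, de Panafieu, Ralaivaosaona, Rasendrahasina and Wagner \cite{DPRRW} for digraphs with prescribed types of strong components. For satisfiability, strong components of every complexity have to be summed at once.

\smallskip
\noi$\bullet$ \textit{Continuum limits.} Goldschmidt and Stephenson \cite{GS23} obtained the scaling limit of the strong components of the uniform critical digraph, as finite directed graphs with edge lengths. Our limits are of the same nature. Unlike \cite{BDW1,GS23}, we describe them by a density, and we do not give a coding by a stochastic process.

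\medskip
\noi\textbf{Plan of the paper.} Section \ref{sec:results} contains the definitions and the statements. The exact formulas for finite systems are proved in Section \ref{sec:exact}, and the limit theorem in Section \ref{sec:limit}. Section \ref{sec:prop} studies the limit, first in the uniform case and then in general. Appendix \ref{sec:app} proves the recurrence for the coefficients.

\section{Exposition of the main results}\label{sec:results}

\subsection{Discrete multiplicative formulas}\label{sec:discrete}

Let $V$ be a finite set of variables. Each $j\in V$ has two \emph{literals}, $j$ and $\bar j$. A \emph{clause} is an unordered pair of literals $\{u,v\}$, read as ``$u$ or $v$''. We allow $v=u$ and $v=\bar u$, and we call the clause \emph{proper} if it involves two variables. A \emph{formula} is a finite multiset of clauses.

Let $\bx=(x_j)_{j\in V}$ be positive weights and let $\theta>0$. We write $\sigma_r(\bx)=\sum_jx_j^r$ and $x(A)=\sum_{j\in A}x_j$, and $x_u$ is the weight of the variable of the literal $u$. In the \emph{multiplicative formula} $F=F(\bx,\theta)$, the multiplicities of the clauses are independent Poisson variables with means
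\begin{equation}\label{eq:rates}
\nu_{\{u,v\}}=\tfrac12\theta x_ux_v\quad(u\ne v),\qquad\nu_{\{u,u\}}=\tfrac14\theta x_u^2 .
\end{equation}
With $\mathtt w=\theta\sigma_1(\bx)\bx$, one has $\theta x_jx_k=w_jw_k/\sigma_1(\mathtt w)$, which is the edge rate of the $\mathtt w$-multiplicative graph of \cite{BDW1}. That graph is critical when $\theta\sigma_2(\bx)=1$.

\medskip
\noi\textbf{The core.} The \emph{implication digraph} of a formula has the literals as vertices, and two arcs $\bar u\to v$ and $\bar v\to u$ for each clause $\{u,v\}$. If $C$ is a strong component, then so is its negation $\bar C$. We say that $C$ is \emph{contradictory} if $C=\bar C$, and \emph{ordinary} otherwise. A formula is satisfiable if and only if it has no contradictory component \cite{APT}. Its \emph{core} consists of the clauses whose arcs lie inside contradictory components.

A formula $H$ on a set $A$ of variables is \emph{strong} if no arc joins two distinct strong components. We denote by $o(H)$ its number of pairs $\{C,\bar C\}$ of ordinary components. Each unused variable of $A$ counts as one such pair. If the clause $\gamma$ has multiplicity $m_\gamma$ in $H$, we set $\wt(H)=\prod_\gamma\nu_\gamma^{m_\gamma}/m_\gamma!$.

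\begin{prop}\label{prop:identity}
For every bounded function $\varphi$,
\begin{equation}\label{eq:identity}
\bE[\varphi(\core F)]=\sum_{A\subset V}2^{|V\setminus A|}\,e^{-\frac\theta4(x(V)+x(A))^2}\sum_{H\text{ strong on }A}(-1)^{o(H)}\wt(H)\,\varphi(\core H).
\end{equation}
\end{prop}
\noi\textbf{Proof.} See Section \ref{sec:pfidentity}.\cqfd

\noi\textbf{The kernel.} For each variable $j$, take $d_j^+$ numbered points marked $j$ and $d_j^-$ numbered points marked $\bar j$. A perfect matching of all these points is called a \emph{pairing}, and it defines a formula. The \emph{degree} of $j$ is $d_j=d_j^++d_j^-$. In a strong formula every arc lies on a cycle, so each variable is either unused or has $d_j^+,d_j^-\ge1$.

A variable is \emph{linear} if $d_j^+=d_j^-=1$. To \emph{remove} a linear variable $j$, we replace its clauses $\{u,j\}$ and $\{\bar j,v\}$ by $\{u,v\}$, or we delete the clause $\{j,\bar j\}$ if its two points are matched together. The \emph{kernel} of $F$ is obtained by removing the linear variables of the formula $\core F$. Each clause $\gamma$ of the kernel comes from a chain of $k_\gamma+1$ clauses of the core, for some $k_\gamma\ge0$.

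A \emph{pattern} $K$ is a pairing on variables $1,\dots,v$, with $v\ge0$, such that $d_a^\pm\ge1$ and $d_a\ge3$ for all $a$. We denote by $m(K)$ its number of clauses, and we set
\[
\bd(K)=(d_1,\dots,d_v),\qquad\mu(K)=\frac{2^{-m(K)}}{v!\,\prod_ad_a^+!\,d_a^-!}.
\]
The pattern is \emph{cubic} if all its degrees equal $3$. Let $\mathcal C$ (resp.\ $\mathcal O$) be the set of strong patterns whose components are all contradictory (resp.\ all ordinary). Both sets contain the empty pattern $\emptyset$.

Numbering the variables of the kernel and the occurrences of each literal uniformly at random gives a pattern $\bK\in\mathcal C$. We give the clauses of the core independent exponential lengths with mean $\theta$, and we denote by $\bL_\gamma$ the total length of the chain that corresponds to $\gamma\in\bK$. Thus $(\bK,\bL)$ belongs to the disjoint union of the sets $\{K\}\times(0,\infty)^{m(K)}$, $K\in\mathcal C$. We equip this space with Lebesgue measure, with unit mass at $\emptyset$. The formula $F$ is satisfiable if and only if $\bK=\emptyset$.

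\subsection{The continuous setting}\label{sec:cont}

\noi\textbf{Parameters.} Fix $\alpha\in\mathbb R$, $\beta\ge0$ and a nonincreasing sequence $\bc=(c_j)_{j\ge1}$ of nonnegative numbers such that
\begin{equation}\label{eq:param}
\sigma_3(\bc)<\infty,\qquad\text{and}\qquad\beta>0\ \text{ or }\ \sigma_2(\bc)=\infty .
\end{equation}
These are the parameters of \cite{BDW1}, where a fourth parameter $\kappa$ can be set to $1$ by scaling. The associated Laplace exponent is
\[
\psi(z)=\alpha z+\tfrac12\beta z^2+\sum_jc_j(e^{-zc_j}-1+zc_j).
\]
By \eqref{eq:param}, $\psi'(z)\to\infty$ as $z\to\infty$.

We consider formulas $F_n=F(\bx^{(n)},\theta_n)$, where each $\bx^{(n)}$ is a finite nonincreasing sequence, completed by zeros. We assume that
\begin{equation}\label{eq:H}
x_j^{(n)}\to c_j\ \text{ for all }j,\qquad\sigma_3(\bx^{(n)})\to\beta+\sigma_3(\bc),\qquad\alpha_n:=\frac1{\theta_n}-\sigma_2(\bx^{(n)})\to\alpha .
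\end{equation}
After a change of scale, these are the conditions of Aldous and Limic \cite{AlLi98}.

\medskip
\noi\textbf{The limit density.} For $y\ge0$, $z\in\mathbb C$ and a finitely supported complex sequence $h=(h_d)_{d\ge2}$, we set
\begin{align}
p(y;z,h)&=e^{(z^2-h_2)y^2-zy}\Big(2-e^{-zy}+e^{-zy}\sum_{d\ge2}h_dy^d\Big),\label{eq:p}\\
P(z,h)&=\exp\big(\alpha(z^2-h_2)+\beta(z^3-2zh_2+h_3)\big)\prod_{j\ge1}p(c_j;z,h).\label{eq:P}
\end{align}
Let $\partial_d$ be the derivative in $h_d$. For a finite sequence $\bd=(d_1,\dots,d_v)$ of integers at least $3$, possibly empty, let $\partial_\bd=\partial_{d_1}\cdots\partial_{d_v}$. An argument $(z,t)$ with $t\ge0$ stands for $(z,h)$ with $h=(t,0,0,\dots)$. We define
\begin{equation}\label{eq:A}
A_\bd(t)=-\frac1{\ii\sqrt\pi}\int_{z_0-\ii\infty}^{z_0+\ii\infty}\partial_2\partial_\bd P(z,t)\,dz,\qquad\text{where }z_0\ge0\text{ and }\psi'(z_0)>0 .
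\end{equation}
For $K\in\mathcal C$ and $\ell\in(0,\infty)^{m(K)}$, with $|\ell|=\sum_\gamma\ell_\gamma$, we then set
\begin{equation}\label{eq:g}
g(K,\ell)=\mu(K)\sum_{K'\in\mathcal O}(-1)^{o(K')}\mu(K')\int_0^\infty\frac{s^{m(K')-\frac12}}{\Gamma(m(K')+\frac12)}\,A_{\bd(K)\bd(K')}(|\ell|+s)\,ds ,
\end{equation}
where $\bd(K)\bd(K')$ is the concatenation of the two sequences.

\begin{thm}\label{thm:main}
Assume \eqref{eq:param}. The integral \eqref{eq:A} converges and does not depend on $z_0$. The series \eqref{eq:g} converges absolutely in $L^1$, and $g$ is a probability density. Under \eqref{eq:H}, the law of the kernel $(\bK_n,\bL_n)$ of $F_n$ converges in total variation to the law with density $g$. In particular,
\[
\bP(F_n\text{ is satisfiable})\longrightarrow\Phi(\alpha,\beta,\bc):=g(\emptyset).
\]
\end{thm}
\noi\textbf{Proof.} See Section \ref{sec:pfmain}.\cqfd

The exponential lengths, the improper clauses and the repeated clauses serve only to make the formulas exact. They have no effect on the limit.

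\begin{cor}\label{cor:simple}
Assume \eqref{eq:param} and \eqref{eq:H}.
\begin{enumerate}
\item[$(i)$] The pair $(\bK_n,(\theta_nk_\gamma)_{\gamma\in\bK_n})$ converges in distribution to the law with density $g$.
\item[$(ii)$] With probability tending to $1$, the core of $F_n$ is unchanged when improper clauses and repetitions are deleted.
\item[$(iii)$] The least number of clauses of $F_n$ violated by an assignment converges in distribution to the same quantity for the limit pattern.
\end{enumerate}
\end{cor}
\noi\textbf{Proof.} See Section \ref{sec:pfmain}.\cqfd

The next result shows that the whole transition takes place in the window \eqref{eq:H}.

\begin{prop}\label{prop:Phi}
Assume \eqref{eq:param}. The function $\alpha\mapsto\Phi(\alpha,\beta,\bc)$ is continuous and nondecreasing, and it tends to $0$ at $-\infty$. As $\alpha\to+\infty$,
\[
1-\Phi(\alpha,\beta,\bc)\sim\frac{\sigma_4(\bc)}{16\,\alpha^2}\quad\text{if }\bc\ne0,\qquad\qquad1-\Phi(\alpha,\beta,0)\sim\frac{\beta^2}{16\,\alpha^3}.
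\]
\end{prop}
\noi\textbf{Proof.} See Section \ref{sec:pfPhi}.\cqfd

\begin{rem}
Let the clauses arrive as $\theta$ increases, and let $\Theta_n$ be the value of $\theta$ at which the formula becomes unsatisfiable. Then $1/\Theta_n-\sigma_2(\bx^{(n)})$ converges in law, and the limit has distribution function $\Phi(\cdot,\beta,\bc)$. For instance, the power-law weights $x_j=j^{-1/\rho}$, $j\le n$, with $2<\rho<3$, give $\beta=0$ and $c_j=j^{-1/\rho}$. The window then has relative width $n^{-(\rho-2)/\rho}$, and the contradictions have lengths of order $n^{(\rho-2)/\rho}$.
\end{rem}

\subsection{The uniform model}

Define $D_0=1$, $D_1=-\frac12$, and then $D_2,D_3,\dots$ by
\begin{equation}\label{eq:rec}
\sum_{r=1}^N\frac{(-4)^r\,\Gamma(r+\frac{N-1}2)}{(N-r)!\,(3r-2)!}\,D_r=0,\qquad N\ge2 .
\end{equation}
This gives $D_2=-2$, $D_3=-\frac{175}8$ and $D_4=-395$. Define $(E_r)$ by the identity of formal series
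\begin{equation}\label{eq:E}
\sum_{r\ge0}E_ry^r=\Big(\sum_{r\ge0}D_r(y/2)^r\Big)^{1/2},\qquad E_0=1 .
\end{equation}
For $\lambda\in\mathbb R$, $t\ge0$ and any $z_0>\max(\lambda/2,0)$, we set
\begin{equation}\label{eq:ft}
f(\lambda,t)=\sum_{r\ge0}\frac{E_r}{\ii\sqrt\pi}\int_{z_0-\ii\infty}^{z_0+\ii\infty}e^{z^3-\lambda z^2-(2z-\lambda)t}(2z-\lambda)^{\frac12-3r}\,dz ,
\end{equation}
using the principal branch. Thus $f(\lambda)=f(\lambda,0)$ is the function in \eqref{eq:f}.

\begin{thm}\label{thm:uniform}
Let $\lambda\in\mathbb R$. The series \eqref{eq:ft} converges absolutely, and the following statements hold.
\begin{enumerate}
\item[$(i)$] If $m=n+\lambda n^{2/3}+o(n^{2/3})$, then $\bP(F(n,m)\text{ is satisfiable})\to f(\lambda)$.
\item[$(ii)$] Let each proper clause on $n$ variables be present independently with probability $(1+\lambda n^{-1/3})/(2n)$. Then $(\bK,(n^{-1/3}k_\gamma)_\gamma)$ converges in distribution. The limit has density $\mu(K)f(\lambda,|\ell|)$ if $K\in\mathcal C$ is cubic, and $0$ otherwise.
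\item[$(iii)$] One has $f(\lambda)\sim3^{-1/2}\exp(-4\lambda^3/27)$ as $\lambda\to+\infty$, and
\[
f(0)=\frac{2\sqrt{2\pi}}3\sum_{r\ge0}\frac{E_r}{8^r\,\Gamma(r+\frac12)} .
\]
\end{enumerate}
\end{thm}
\noi\textbf{Proof.} See Section \ref{sec:pfuniform}.\cqfd

Summing the last series numerically gives $f(0)\approx0.9062$. Since $f(\lambda)=\Phi(-\lambda,1,0)$, Proposition \ref{prop:Phi} gives $1-f(\lambda)\sim1/(16|\lambda|^3)$ as $\lambda\to-\infty$, in agreement with \cite{Kim08}.

\section{Exact formulas}\label{sec:exact}

\subsection{Proof of Proposition \ref{prop:identity}}\label{sec:pfidentity}

For $B\subset V$, let $F_B$ be the formula on $B$ made of the clauses of $F$ whose variables all lie in $B$. For functions on the subsets of $V$, define
\[
(X*X')(B)=\sum_{A\subset B}X(A)\,X'(B\setminus A)\,e^{-\theta x(A)x(B\setminus A)} .
\]
Multiplication by $e^{\theta x(B)^2/2}$ turns $*$ into the usual convolution of set functions. So $*$ is associative and commutative, with unit $\mathbf 1_{\{B=\emptyset\}}$.

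A set of literals is \emph{consistent} if it contains no pair $u,\bar u$, and \emph{closed} if no arc leaves it. A \emph{sink} is a closed strong component. Let $\mathcal S(B)$ be the family of consistent unions of sinks of $F_B$, including the empty union. For $S\in\mathcal S(B)$, let $s(S)$ be the number of sinks in $S$. We set
\begin{align*}
T(B)&=\bE[\varphi(\core F_B)],&W(B)&=\bE\big[\mathbf 1_{\{F_B\text{ is strong}\}}(-1)^{o(F_B)}\varphi(\core F_B)\big],\\
Z(B)&=2^{|B|}e^{-\theta x(B)^2/4},&Y(B)&=\bE\sum_{S\in\mathcal S(B):\,|S|=|B|}(-1)^{s(S)}.
\end{align*}
By \eqref{eq:rates}, $Z(B)$ is the mean number of satisfying assignments of $F_B$.

Let $S$ be a consistent set of literals whose set of variables is $A\subset B$. Then $S\in\mathcal S(B)$ if and only if $S\in\mathcal S(A)$ and no clause joins a literal of $\bar S$ to a variable of $B\setminus A$. The latter event has probability $e^{-\theta x(A)x(B\setminus A)}$. This event, $F_A$ and $F_{B\setminus A}$ are independent.

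Suppose that $S\in\mathcal S(B)$. No arc leaves $S$ and no arc enters $\bar S$, so $\core F_B=\core F_{B\setminus A}$. Moreover, every clause of $F_B$ that involves a variable of $A$ contains a literal of $S$. Hence the satisfying assignments of $F_B$ that make $S$ true correspond to the satisfying assignments of $F_{B\setminus A}$. Identifying an assignment with its set $\tau$ of true literals, we obtain
\begin{align*}
(Y*Z)(B)&=\bE\sum_{\tau\text{ satisfies }F_B}\ \sum_{S\in\mathcal S(B):\,S\subset\tau}(-1)^{s(S)},\\
(Y*T)(B)&=\bE\Big[\varphi(\core F_B)\sum_{S\in\mathcal S(B)}(-1)^{s(S)}\Big].
\end{align*}

A satisfying assignment $\tau$ is closed and consistent. If $B\ne\emptyset$, it contains at least one sink, and every union of sinks contained in $\tau$ belongs to $\mathcal S(B)$. The inner sum in the first line therefore vanishes, and $Y*Z$ is the unit.

The sum in the second line is a product over the pairs $\{C,\bar C\}$ of ordinary components. The factor is $1$, $0$ or $-1$ according as the pair contains zero, one or two sinks. If $F_B$ is strong, the product is $(-1)^{o(F_B)}$. If it is not, some sink $C$ has an entering arc. Then $\bar C$ is not a sink, so $C$ is ordinary and its factor is $0$. Hence $Y*T=W$, and consequently $T=Z*W$.

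Finally, $\bP(F_A=H)=e^{-\theta x(A)^2}\wt(H)$, and
\[
x(A)^2+\tfrac14x(V\setminus A)^2+x(A)x(V\setminus A)=\tfrac14(x(V)+x(A))^2 .
\]
So the identity $T(V)=(Z*W)(V)$ is \eqref{eq:identity}.\cqfd

\subsection{The law of the kernel}

In this section we write $\bx,\theta$ for $\bx^{(n)},\theta_n$. The discrete analogue of $P$ is
\begin{equation}\label{eq:Pn}
P_n(z,h)=e^{\alpha_n(z^2-h_2)}\prod_jp(x_j;z,h)=e^{(z^2-h_2)/\theta}\prod_j\Big(2e^{-zx_j}-e^{-2zx_j}+e^{-2zx_j}\sum_{d\ge2}h_dx_j^d\Big).
\end{equation}
Define $A_\bd^{(n)}$ and $g_n$ by \eqref{eq:A} and \eqref{eq:g}, with $P_n$ in place of $P$. Here any real $z_0$ may be used, since the integrand is entire and is $O(e^{-(\operatorname{Im}z)^2/\theta})$ in vertical strips.

\begin{prop}\label{prop:density}
The pair $(\bK_n,\bL_n)$ has density $g_n$.
\end{prop}

\noi\textbf{Proof.} We apply \eqref{eq:identity} to the function $\varphi$ that gives the conditional expectation, given the core, of a bounded test function of $(\bK_n,\bL_n)$. The sum in \eqref{eq:identity} converges absolutely, so we may regroup its terms.

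A formula $H$ with $b$ clauses of the form $\{u,u\}$ arises from $2^{-b}\prod_jd_j^+!\,d_j^-!/\prod_\gamma m_\gamma!$ pairings. So the sum over formulas with weight $\wt(H)$ is a sum over pairings with weight
\[
(\theta/2)^{\#\text{clauses}}\prod_j\frac{x_j^{d_j}}{d_j^+!\,d_j^-!}.
\]

Conversely to the removal of a linear variable, a pairing with $m$ clauses can be extended by a new linear variable in $2m+1$ ways. There are two ways to insert it into each clause, and one way to match its points together. An insertion subdivides two arcs. In a strong formula it leaves the number and the types of the components unchanged. Matching the two points together adds one ordinary pair. Neither operation affects the property of being strong.

A strong pairing on $A$ is therefore described by the following data:
\begin{itemize}
\item the set of unused variables, each of which contributes a sign $-1$;
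\item two patterns $K\in\mathcal C$ and $K'\in\mathcal O$, with an injection of their variables into $V$;
\item a set of $k$ linear variables in the core and a set of $k'$ other linear variables, with their arrangements.
\end{itemize}
Let $m=m(K)$ and $m'=m(K')$. Each pairing is described $v!\,v'!$ times, where $v,v'$ are the numbers of variables of $K,K'$; the factors $\mu(K)\mu(K')$ compensate for this. Apart from the powers $x_j^{d_j}$, the two patterns thus contribute $\mu(K)\theta^m$ and $(-1)^{o(K')}\mu(K')\theta^{m'}$.

\smallskip
\noi\textit{Linear variables of the core.} Given the numbers $k_\gamma$, which sum to $k$, there are $2^kk!$ arrangements, each of weight $(\theta/2)^k$. The lengths then have independent gamma laws. By the multinomial theorem,
\begin{equation}\label{eq:lin1}
\theta^m\sum_{(k_\gamma)}\theta^kk!\prod_{\gamma\in K}\frac{(\ell_\gamma/\theta)^{k_\gamma}e^{-\ell_\gamma/\theta}}{\theta\,k_\gamma!}=e^{-|\ell|/\theta}|\ell|^k .
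\end{equation}

\noi\textit{Other linear variables.} Adding them one at a time, we see that their signed number of arrangements is $\prod_{a=0}^{k'-1}(2(m'+a)-1)$. For all $m',k'\ge0$, Euler's integral gives
\begin{equation}\label{eq:lin2}
\theta^{m'+k'}\prod_{a=0}^{k'-1}\big(m'+a-\tfrac12\big)=-\sqrt\theta\int_0^\infty\frac{s^{m'-\frac12}}{\Gamma(m'+\frac12)}\,\frac d{ds}\big(e^{-s/\theta}s^{k'}\big)\,ds .
\end{equation}

It remains to use the Gaussian integral
\[
e^{-\frac\theta4(x(V)+x(A))^2}=\frac1{\ii\sqrt{\pi\theta}}\int_{z_0-\ii\infty}^{z_0+\ii\infty}e^{z^2/\theta-zx(V)-zx(A)}\,dz .
\]
Its factor $\theta^{-1/2}$ cancels the factor $\sqrt\theta$ in \eqref{eq:lin2}. For fixed $K$ and $K'$, the remaining sums are finite and factorize over the variables. A variable $j$ contributes:
\begin{itemize}
\item $2e^{-zx_j}$ if it lies outside $A$, and $-e^{-2zx_j}$ if it lies in $A$ and is unused;
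\item $(|\ell|+s)x_j^2e^{-2zx_j}$ if it is linear, the two kinds being added together;
\item $x_j^de^{-2zx_j}$ if it is the image of a variable of degree $d$ of $K$ or $K'$.
\end{itemize}
By \eqref{eq:Pn}, the sum over injections, multiplied by $e^{(z^2-|\ell|-s)/\theta}$, equals $\partial_{\bd(K)\bd(K')}P_n(z,|\ell|+s)$. The derivative in \eqref{eq:lin2} becomes $\partial_2$, and we obtain \eqref{eq:g} with $A^{(n)}$ in place of $A$.\cqfd

\section{The limit theorem}\label{sec:limit}

\subsection{Absolute bounds}

For $\bd=(d_1,\dots,d_v)$ and $u\ge0$, set
\[
\omega_\bd(u)=\frac1{v!}\prod_{a=1}^v\frac{(2^{d_a}-2)\,u^{d_a}}{d_a!}.
\]
These are the weights that appear when the signs and the requirement of being strong are dropped.

\begin{lem}\label{lem:count}
Let $(B_\bd)$ be nonnegative measurable functions that are symmetric in the entries of $\bd$. Then
\begin{multline}\label{eq:count}
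\sum_{K\in\mathcal C}\sum_{K'\in\mathcal O}\mu(K)\mu(K')\int d\ell\int_0^\infty\frac{s^{m(K')-\frac12}}{\Gamma(m(K')+\frac12)}B_{\bd(K)\bd(K')}(|\ell|+s)\,ds\\
\le\frac2{\sqrt\pi}\int_0^\infty\sum_\bd\omega_\bd(u)B_\bd(u^2)\,du .
\end{multline}
\end{lem}

\noi\textbf{Proof.} Let $M=m(K)+m(K')$. By Dirichlet's formula, the double integral equals $\int_0^\infty t^{M-1/2}B_{\bd(K)\bd(K')}(t)\,dt/\Gamma(M+\frac12)$. Interleaving the variables of $K$ and $K'$ in all possible ways gives distinct patterns of total weight $\mu(K)\mu(K')$. Distinct pairs $(K,K')$ give distinct patterns. So we may bound the sum by a single sum over all patterns.

There are $(2M-1)!!=2^M\Gamma(M+\frac12)/\sqrt\pi$ matchings of $2M$ points. Moreover, the sum of $1/(d^+!\,d^-!)$ over $d^\pm\ge1$ with $d^++d^-=d$ is $(2^d-2)/d!$. The change of variable $t=u^2$ now gives \eqref{eq:count}.\cqfd

We introduce
\begin{gather*}
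q(B)=\sum_{d\ge3}\frac{(2^d-2)B^d}{d!}=(e^B-1)^2-B^2,\qquad\Psi_n(z)=\sum_jx_j^2(1-e^{-zx_j}),\\
R(a,b,B)=2-e^{-a}+e^{-a}\big(b^2+q(B)\big),\qquad G(a,b,B)=e^{a^2-b^2-a}R(a,b,B).
\end{gather*}

\begin{lem}\label{lem:major}
Let $z=z_0+\ii\zeta$ with $z_0\ge0$, and let $0\le u\le U$. Then
\begin{multline}\label{eq:major}
\sum_\bd\omega_\bd(U)\,|\partial_2\partial_\bd P_n(z,u^2)|\le\big(|\alpha_n|+2\sigma_3(\bx)(|z|+U)\big)\\
\times\exp\Big(\alpha_n(z_0^2-u^2)-\zeta^2\big(\alpha_n+\Psi_n(z_0)\big)\Big)\prod_jG(z_0x_j,ux_j,Ux_j).
\end{multline}
\end{lem}

\noi\textbf{Proof.} Fix $h_2=u^2$. For a power series in $(h_d)_{d\ge3}$, let $\|\cdot\|$ be the number obtained by replacing the coefficients by their moduli and setting $h_d=(2^d-2)U^d/d!$. This norm is submultiplicative. By Taylor's formula, the left side of \eqref{eq:major} is $\|\partial_2P_n\|$.

Fix $y>0$, and put $a=z_0y$, $\eta=\zeta y$, $b=uy$, $B=Uy$ and $\rho=e^{-a}(1-b^2)$. By \eqref{eq:p},
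\[
\|p(y;z,\cdot)\|=e^{a^2-\eta^2-b^2-a}\big(|2-\rho e^{-\ii\eta}|+e^{-a}q(B)\big).
\]
If $\rho\le0$, then $|2-\rho e^{-\ii\eta}|\le2-\rho$. If $\rho>0$, then $\rho\le e^{-a}\le1$ and
\[
|2-\rho e^{-\ii\eta}|^2=(2-\rho)^2+4\rho(1-\cos\eta)\le(2-\rho)^2e^{2\rho\eta^2}.
\]
In both cases,
\begin{equation}\label{eq:onefactor}
\|p(y;z,\cdot)\|\le G(a,b,B)\,e^{-\eta^2(1-e^{-a})}.
\end{equation}
Next,
\[
\partial_2p=-y^2e^{(z^2-h_2)y^2-zy}\Big(2(1-e^{-zy})+e^{-zy}\sum_{d\ge2}h_dy^d\Big).
\]
We have $|1-e^{-zy}|\le|z|y$ and $R(a,b,B)\ge1$. We also have
\[
\frac{e^{-a}(b^2+q(B))}{R(a,b,B)}\le1\wedge(e^B-1)^2\le2B .
\]
Hence $\|\partial_2p\|$ is at most $2y^3(|z|+U)$ times the right side of \eqref{eq:onefactor}. We conclude by applying the product rule to the first expression in \eqref{eq:Pn}.\cqfd

Observe that $G(b,b,b)=1$ for all $b\ge0$. The following lemma shows that there is a strict gain when the first argument is a little smaller.

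\begin{lem}\label{lem:G}
$(i)$ For every $M$ there is $C_M$ such that $G(z_0y,uy,Uy)\le\exp(C_My^3)$ for all $z_0,u,U,y\in[0,M]$.

\noi$(ii)$ For all $b\ge0$, $\ G(\frac{17}{18}b,b,b)\le\exp\big(-\frac1{54}b^2(b\wedge1)\big)$.
\end{lem}

\noi\textbf{Proof.} The function $\log G(z_0y,uy,Uy)$ is smooth, and its Taylor coefficients in $y$ of orders $0$, $1$ and $2$ vanish. This proves $(i)$.

For $(ii)$, set $\varepsilon=e^{-b}$. For $0\le\delta\le b$, a direct computation gives
\[
\phi(\delta):=\log G(b-\delta,b,b)=\delta^2-2b\delta+2\delta+\log\big(1-2\varepsilon+2\varepsilon e^{-\delta}\big).
\]
The argument of the logarithm is at least $1-2\varepsilon+2\varepsilon^2\ge\frac12$. We have $\phi(0)=0$ and
\[
\phi'(0)=-2(b-1+e^{-b})\le-\tfrac23b(b\wedge1).
\]
With $\xi=2\varepsilon e^{-\delta}/(1-2\varepsilon+2\varepsilon e^{-\delta})\ge0$, we find $\phi''=(1+\xi)(2-\xi)\le3(2-\xi)_+$. Moreover,
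\[
2-\xi=\frac{2(1-2\varepsilon+\varepsilon e^{-\delta})}{1-2\varepsilon+2\varepsilon e^{-\delta}}\le4(1-\varepsilon)\le4(b\wedge1).
\]
Therefore $\phi(\delta)\le(b\wedge1)(6\delta^2-\frac23b\delta)$, and we take $\delta=b/18$.\cqfd

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:simple}}\label{sec:pfmain}

\noi\textbf{Convergence of the integrands.} Let $z$ and finitely many of the $h_d$ vary in a compact set, the other $h_d$ being zero. Uniformly as $y\to0$,
\[
p(y;z,h)=\exp\big((z^3-2zh_2+h_3)y^3+O(y^4)\big).
\]
So the product \eqref{eq:P} defines an entire function. Split the product in \eqref{eq:Pn} at an index $J$, let $n\to\infty$, and then let $J\to\infty$. Since $\sum_{j>J}x_j^4\le x_J\sigma_3(\bx)$, assumption \eqref{eq:H} shows that $P_n\to P$ locally uniformly. The derivatives therefore converge as well.

In the same way, $\Psi_n(z)\to\Psi(z):=\psi'(z)-\alpha$ for $z\ge0$. As $\Psi$ is unbounded and $\Psi_n\le\sigma_2(\bx^{(n)})$, we get $\theta_n\to0$.

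Fix $z_0\ge0$ with $\psi'(z_0)>0$, and fix $U\ge1$. By Lemma \ref{lem:major} and Lemma \ref{lem:G}$(i)$, for large $n$ and all $u\le U$, the left side of \eqref{eq:major} is at most $C(1+|\zeta|)e^{-\psi'(z_0)\zeta^2/2}$. By dominated convergence, the integral \eqref{eq:A} converges and
\begin{equation}\label{eq:ptw}
A_\bd^{(n)}(t)\longrightarrow A_\bd(t)\qquad\text{for all }\bd\text{ and }t\ge0 .
\end{equation}
In particular, $A_\bd$ does not depend on $z_0$. The same bound gives, for large $n$,
\begin{equation}\label{eq:small}
\sup_{u\le U}\ \sum_\bd\omega_\bd(U)\,|A_\bd^{(n)}(u^2)|\le C_U .
\end{equation}

\noi\textbf{Large lengths.} Choose $u_0$ such that $\Psi(\frac{17}{18}u_0)>54(|\alpha|+2)$. For large $n$, the same inequality holds with $\Psi_n$ and $\alpha_n$. For $u\ge u_0$, we compute $A_\bd^{(n)}(u^2)$ on the line $z_0=\frac{17}{18}u$. On this line, $\alpha_n+\Psi_n(z_0)\ge1$. Since $b\wedge1\ge1-e^{-b}$, Lemma \ref{lem:G}$(ii)$ gives
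\[
e^{\alpha_n(z_0^2-u^2)}\prod_jG(z_0x_j,ux_j,ux_j)\le\exp\big(|\alpha_n|u^2-\tfrac1{54}u^2\Psi_n(u)\big)\le e^{-2u^2}.
\]
Integrating \eqref{eq:major} with $U=u$, we get
\begin{equation}\label{eq:large}
\sum_\bd\omega_\bd(u)\,|A_\bd^{(n)}(u^2)|\le Ce^{-u^2},\qquad u\ge u_0 ,
\end{equation}
where $C$ does not depend on $n$ or $u$.

\medskip
\noi\textbf{Conclusion.} By Fatou's lemma, \eqref{eq:small} and \eqref{eq:large} also hold for $A_\bd$. Lemma \ref{lem:count} then shows that \eqref{eq:g} converges absolutely in $L^1$, and that
\[
\|g_n-g\|_1\le\frac2{\sqrt\pi}\int_0^\infty\sum_\bd\omega_\bd(u)\,\big|A_\bd^{(n)}(u^2)-A_\bd(u^2)\big|\,du .
\]
Fix $u$, and let $U=2u+1$. Then $\omega_\bd(u)\le2^{-(d_1+\dots+d_v)}\omega_\bd(U)$. By \eqref{eq:small}, the tails of the sum over $\bd$ are thus small uniformly in $n$, and by \eqref{eq:ptw} this sum tends to $0$. By \eqref{eq:small} and \eqref{eq:large}, it is at most $C'e^{-u^2}$ for all $u$. Hence $\|g_n-g\|_1\to0$. By Proposition \ref{prop:density}, $g$ is a probability density, and Theorem \ref{thm:main} follows.\cqfd

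\noi\textbf{Proof of Corollary \ref{cor:simple}.} Given the core, the length of $\gamma$ has a gamma law with mean $\theta_n(k_\gamma+1)$ and variance $\theta_n^2(k_\gamma+1)$. The lengths and their number are tight, so the means are tight too. As $\theta_n\to0$, the variances tend to $0$ in probability. This proves $(i)$.

The limit lengths are positive. So, with probability tending to $1$, all the $k_\gamma$ are at least $1$, and every clause of the core involves a linear variable of the core. Such a clause is not repeated and is not of the form $\{u,u\}$. Nor is it of the form $\{j,\bar j\}$, since $j$ would then form an ordinary pair. A subformula of $F_n$ that contains $\core F_n$ has the same core, and $(ii)$ follows.

Finally, the quantity in $(iii)$ is the least number of clauses that must be deleted to destroy all closed walks passing through two opposite literals. These walks lie in the core, and they traverse each chain entirely or not at all. So this quantity is the same for $F_n$ and for $\bK_n$.\cqfd

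\section{Properties of the limit}\label{sec:prop}

We first record that $\Phi$ is nondecreasing and continuous in $\alpha$. Monotonicity holds because increasing $\theta$ adds clauses. For continuity, let $\alpha^k\to\alpha$. Choose $n_k\to\infty$ such that the formula with weights $\bx^{(n_k)}$ and $1/\theta=\alpha^k+\sigma_2(\bx^{(n_k)})$ is satisfiable with probability within $1/k$ of $\Phi(\alpha^k,\beta,\bc)$. These formulas satisfy \eqref{eq:H}, so $\Phi(\alpha^k,\beta,\bc)\to\Phi(\alpha,\beta,\bc)$ by Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:uniform}}\label{sec:pfuniform}

Take $x_j=n^{-1/3}$ for $j\le n$, and choose $\theta_n$ so that each proper clause is present with probability $(1+\lambda n^{-1/3})/(2n)$. Then $\theta_n=n^{-1/3}(1+\lambda n^{-1/3}+O(1/n))$, and \eqref{eq:H} holds with $(\alpha,\beta,\bc)=(-\lambda,1,0)$. By \eqref{eq:P}, $A_\bd=0$ unless all the entries of $\bd$ equal $3$. In that case, $A_\bd$ equals
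\begin{equation}\label{eq:Ahom}
A(t)=\frac1{\ii\sqrt\pi}\int_{z_0-\ii\infty}^{z_0+\ii\infty}(2z-\lambda)\,e^{z^3-\lambda z^2-(2z-\lambda)t}\,dz .
\end{equation}
By Cauchy's theorem, any $z_0>\max(\lambda/2,0)$ may be used here.

\medskip
\noi\textbf{The coefficients.} Take $r$ numbered vertices with in-degree $1$ and out-degree $2$, and $r$ with in-degree $2$ and out-degree $1$. Among the $(3r)!$ bijections from the outgoing to the incoming half-arcs, let $N_r$ be the number that give a strongly connected digraph. Set $s_r=N_r/(4^rr!^2)$. Lemma \ref{lem:rec} in the appendix states that
\begin{equation}\label{eq:Ds}
\sum_{r\ge0}D_ry^r=\exp\Big(-\sum_{r\ge1}s_ry^r\Big).
\end{equation}

A cubic pattern has $2r$ variables and $3r$ clauses, for some $r$. Suppose that it belongs to $\mathcal O$ and has a single pair of components. Choose one of the two, and change the signs of the variables so that its literals are all positive. The pattern then becomes a strongly connected digraph as above, with any assignment of the two vertex types. So there are $2^{2r-1}\binom{2r}rN_r$ such patterns, and their total $\mu$-weight is $2^{-r-1}s_r$.

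By the exponential formula, \eqref{eq:Ds} and \eqref{eq:E}, the sum of $(-1)^{o(K')}\mu(K')$ over cubic $K'\in\mathcal O$ with $3r$ clauses is $E_r$. Moreover,
\begin{equation}\label{eq:Ebound}
|E_r|\le2^{-r}[y^r]\exp\Big(\sum_{k\ge1}s_ky^k\Big)\le\frac{(3r)!}{8^r\,r!^2},
\end{equation}
because the coefficient in the middle counts some of the $(3r)!$ bijections, with weight $1/(4^rr!^2)$. For cubic $K$, formula \eqref{eq:g} becomes $g(K,\ell)=\mu(K)f(\lambda,|\ell|)$, where
\begin{equation}\label{eq:fA}
f(\lambda,t)=\sum_{r\ge0}E_r\int_0^\infty\frac{s^{3r-\frac12}}{\Gamma(3r+\frac12)}A(t+s)\,ds .
\end{equation}
As $\operatorname{Re}(2z-\lambda)>0$, we may integrate in $s$ first, and this gives \eqref{eq:ft}. By \eqref{eq:Ebound}, the sum of $|E_r|s^{3r}/\Gamma(3r+\frac12)$ is at most $Ce^{s^{3/2}}$. On the line $z_0=\sqrt{2t/3}$, with $t$ large, \eqref{eq:Ahom} gives $|A(t)|\le\exp(-\frac43\sqrt{2/3}\,t^{3/2}+O(t))$. Since $\frac43\sqrt{2/3}>1$, the series converges absolutely for every $t$.

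\medskip
\noi\textbf{Proof of $(i)$ and $(ii)$.} Statement $(ii)$ now follows from Corollary \ref{cor:simple}. The formula in $(ii)$ has $n+\lambda n^{2/3}+O_{\bP}(\sqrt n)$ clauses, and given that it has $m$ clauses, it is distributed as $F(n,m)$. The probability that $F(n,m)$ is satisfiable is nonincreasing in $m$. So all its limit points in $(i)$ lie between $f(\lambda+\varepsilon)$ and $f(\lambda-\varepsilon)$, for every $\varepsilon>0$. As $f$ is continuous, $(i)$ follows.

\medskip
\noi\textbf{Proof of $(iii)$.} The substitution $w=z^3$ and Hankel's formula give
\[
\frac1{2\pi\ii}\int_{z_0-\ii\infty}^{z_0+\ii\infty}e^{z^3}z^{\frac12-3r}\,dz=\frac1{3\,\Gamma(r+\frac12)},
\]
and the value of $f(0)$ follows.

Let $\lambda\ge1$. On the line $z_0=2\lambda/3$, the term $r=0$ of \eqref{eq:f} equals
\[
\frac{e^{-4\lambda^3/27}}{\sqrt\pi}\int_{\mathbb R}\Big(\frac\lambda3+2\ii\zeta\Big)^{1/2}e^{-\lambda\zeta^2-\ii\zeta^3}\,d\zeta\ \sim\ \frac{e^{-4\lambda^3/27}}{\sqrt3}\qquad(\lambda\to\infty).
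\]
For the other terms we use \eqref{eq:fA}, with $s=u^2$. Since $(3r)!\le2r\,\Gamma(3r+\frac12)$ for $r\ge1$, the bound \eqref{eq:Ebound} gives
\[
\sum_{r\ge1}\frac{|E_r|\,u^{6r}}{\Gamma(3r+\frac12)}\le\frac{u^6}4\sum_{r\ge0}\frac{(u^6/8)^r}{r!^2}\le\frac{u^6}4\,e^{u^3/\sqrt2}.
\]
On the line $z_0=2\lambda/3+u/2$, formula \eqref{eq:Ahom} gives
\[
|A(u^2)|\le C\,\frac{\lambda+u}{\sqrt\lambda}\,\exp\Big(-\frac{4\lambda^3}{27}-\frac{\lambda u^2}{12}-\frac{7u^3}8\Big).
\]
As $7/8>1/\sqrt2$, the terms with $r\ge1$ contribute $O(\lambda^{-3}e^{-4\lambda^3/27})$ in total. This completes the proof.\cqfd

\subsection{Proof of Proposition \ref{prop:Phi}}\label{sec:pfPhi}

\noi\textbf{The limit at $-\infty$.} Set $\tau_J=\beta+\sum_{j>J}c_j^3$, which is positive by \eqref{eq:param}. There is a sequence of integers $J\to\infty$ along which $c_{J+1}^3/\tau_J\to0$. Otherwise $\tau_J$ would decay geometrically, so that $\beta=0$ and $\sigma_2(\bc)<\infty$.

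Fix $\lambda$, and let $\alpha^J=-\lambda\tau_J^{2/3}-\sum_{j\le J}c_j^2$. Take formulas that satisfy \eqref{eq:H} with parameters $(\alpha^J,\beta,\bc)$, and delete their first $J$ variables together with the clauses that involve them. This can only increase the probability of satisfiability. Multiply the remaining weights by $\tau_J^{-1/3}$ and $\theta_n$ by $\tau_J^{2/3}$, which does not change the law of the formula.

If $n=n(J)$ grows fast enough, the resulting formulas satisfy \eqref{eq:H} with parameters $(-\lambda,1,0)$. Hence $\limsup_J\Phi(\alpha^J,\beta,\bc)\le f(\lambda)$. By monotonicity, $\Phi(-\infty,\beta,\bc)\le f(\lambda)$ for every $\lambda$, and this limit is $0$ by Theorem \ref{thm:uniform}$(iii)$.

\medskip
\noi\textbf{The behaviour at $+\infty$.} Let $\alpha\ge1$. We apply Lemmas \ref{lem:major} and \ref{lem:G} on the line $z_0=\frac{17}{18}u$, with $U=u\vee1$, and let $n\to\infty$. Since $1-(\frac{17}{18})^2>\frac1{10}$, we obtain
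\begin{equation}\label{eq:alphabig}
\sum_\bd\omega_\bd(u\vee1)\,|A_\bd(u^2)|\le C(\sqrt\alpha+u)\,e^{-\alpha u^2/10},\qquad u\ge0 ,
\end{equation}
where $C$ does not depend on $\alpha$. Now $1-\Phi$ is the integral of \eqref{eq:g} over $K\ne\emptyset$. By \eqref{eq:count} and \eqref{eq:alphabig}, for each fixed $M$ the terms with $m(K)+m(K')\ge M$ contribute $O(\alpha^{-M})$.

Consider next a term with $K'=\emptyset$, and write $m=m(K)$ and $\bd=\bd(K)$. Take $z_0=0$ and $z=\ii\zeta/\sqrt\alpha$ in \eqref{eq:A}. By dominated convergence, justified by \eqref{eq:major},
\[
\alpha^{-1/2}A_\bd(s/\alpha)\longrightarrow e^{-s}\,\partial_\bd P(0,0)\qquad(\alpha\to\infty).
\]
The number $\partial_\bd P(0,0)$ does not depend on $\alpha$. By \eqref{eq:alphabig}, the term equals
\[
\mu(K)\int_0^\infty\frac{t^{m-\frac12}}{\Gamma(m+\frac12)}A_\bd(t)\,dt=\big(\mu(K)\,\partial_\bd P(0,0)+o(1)\big)\,\alpha^{-m}.
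\]

Nonempty patterns have at least two clauses. The only element of $\mathcal C$ with two clauses is $\{1,1\},\{\bar1,\bar1\}$. It has weight $\mu=1/16$, and $\partial_4P(0,0)=\sigma_4(\bc)$. This settles the case $\bc\ne0$.

If $\bc=0$, only cubic patterns contribute. The cubic elements of $\mathcal C$ with three clauses are $\{1,1\},\{2,2\},\{\bar1,\bar2\}$ and the three patterns obtained from it by changes of sign. Each has weight $\mu=1/64$, and $\partial_3^2P(0,0)=\beta^2$. This completes the proof.\cqfd

\appendix
\section{The recurrence for the coefficients}\label{sec:app}

The numbers $s_r$ are the leading constants in the enumeration of sparse strong digraphs \cite{Wr77,DPRRW}. We derive here the form that is used above.

\begin{lem}\label{lem:rec}
The numbers $D_r$ defined by \eqref{eq:rec} satisfy \eqref{eq:Ds}.
\end{lem}

\noi\textbf{Proof.} Let $D_r$ now denote the coefficients of the right side of \eqref{eq:Ds}. Since $N_1=2$, we have $D_1=-\frac12$. It remains to check \eqref{eq:rec}.

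Give a multidigraph the weight $\theta^{\#\text{arcs}}$ divided by the product of the factorials of its arc multiplicities; loops are allowed. Let $\epsilon_k$ be the total weight of the multidigraphs on $k$ labelled vertices that have no arc between distinct strong components, with a sign $-1$ for each component. Consider the random multidigraph on $n\ge1$ vertices whose multiplicities are independent Poisson variables with mean $\theta$. It has at least one sink, so inclusion--exclusion over sets of sinks gives
\begin{equation}\label{eq:sinks}
\sum_{k=0}^n\binom nk\epsilon_k\,e^{-\theta kn}=0 .
\end{equation}

We remove isolated and linear vertices, as in Proposition \ref{prop:density}. A linear vertex is inserted in one of the existing arcs, or it forms a new loop with sign $-1$. Therefore
\[
\sum_{k\ge0}\epsilon_k\frac{z^k}{k!}=e^{-z}\sum_{v,m}a_{v,m}\,z^v\theta^m(1-\theta z)^{1-m},
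\]
where $a_{v,m}$ is the signed weight, at $\theta=1$ and divided by $v!$, of the digraphs that have $v$ vertices, $m$ arcs and all total degrees at least $3$. Write $r=m-v$. For $r=0$ there is only the term $a_{0,0}=1$. For $r\ge1$ one has $2\le m\le3r$, and $a_{2r,3r}=D_r$ by the exponential formula.

Put $B=(e^{\theta n}-1)/(\theta n)$ and $w=\theta zB$. Then \eqref{eq:sinks} reads
\begin{equation}\label{eq:formal}
[w^n]\ e^{nw}\sum_{v,m}a_{v,m}\,\theta^{m-v}(w/B)^v(1-w/B)^{1-m}=0 .
\end{equation}
This is an identity of power series in $\theta$, in which $1-w/B=(1-w)+\frac12w\theta n+O((\theta n)^2)$. We fix $N\ge2$, extract the coefficient of $\theta^N$, and let $n\to\infty$.

Set $I_k=\int_0^\infty y^ke^{-y^2/2}dy$. We have $n^{n-l}/(n-l)!=(n^n/n!)\prod_{a<l}(1-a/n)$. A Riemann sum therefore gives, for fixed $j\ge0$ and $k\ge1$,
\[
[w^n]\,e^{nw}w^j(1-w)^{-k}\sim\frac{n^n}{n!}\;\frac{n^{k/2}\,I_{k-1}}{(k-1)!}.
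\]
For $r\ge1$, the coefficient of $\theta^N$ in the term $(v,m)$ is a finite combination of terms $n^{N-r}w^j(1-w)^{1-m-l}$ with $0\le l\le N-r$. After division by $n^n/n!$, such a term contributes order $n^{N-r+(m+l-1)/2}$. The exponent is at most $(3N-1)/2$, with equality only if $m=3r$ and $l=N-r$. The term $r=0$ contributes $O(n^N)$, which is of smaller order. The leading terms of \eqref{eq:formal} must cancel, so
\[
\sum_{r=1}^ND_r\binom{1-3r}{N-r}2^{-(N-r)}\frac{I_{N+2r-2}}{(N+2r-2)!}=0 .
\]
Finally, $\binom{1-3r}{N-r}=(-1)^{N-r}\frac{(N+2r-2)!}{(N-r)!\,(3r-2)!}$ and $I_k=2^{(k-1)/2}\,\Gamma(\frac{k+1}2)$. This gives \eqref{eq:rec}.\cqfd

\end{document}
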